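\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\defect}{defect}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}\,}
\newcommand{\parit}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{Steiner's isoperimetric problem for the 600-cell and the 24-cell}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the regular 600-cell has the least surface area among four-dimensional convex polytopes of a given volume with at most 120 vertices.
The regular 24-cell has the same property among convex polytopes with 24 octahedral facets.
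\end{abstract}

\section{Introduction}

Let $P\subset\RR^4$ be a convex polytope with nonempty interior.
We write $\vol$ for four-dimensional volume and $\area$ for three-dimensional volume.
The \emph{isoperimetric ratio} of $P$ is
\[I(P)=\frac{(\area\partial P)^4}{(\vol P)^3}.\]
It is scale invariant, so it is enough to consider \emph{normalized} polytopes, meaning that $\area\partial P=4\vol P$.
In this case $I(P)=64\area\partial P$.
A regular polytope is normalized when its inradius is $1$.

In 1842, Jakob Steiner \cite{steiner} conjectured that each Platonic solid has the best isoperimetric ratio in its combinatorial type.
The tetrahedron was already known, and he settled the octahedron.
L\'aszl\'o Fejes T\'oth \cite{ft48} proved that the cube and the dodecahedron are optimal even among all polyhedra with the same number of faces; for a partial result on the icosahedron, see \cite{bezdek}.
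Fejes T\'oth also looked for such characterizations of regular polytopes in higher dimensions \cite{ft55}.

If the number of facets is prescribed, then by Lindel\"of's theorem the optimal polytope is circumscribed about a ball.
This reduction translates the facet hyperplanes, which splits nonsimple vertices.
So it is not available if we prescribe the number of vertices, or a nonsimple combinatorial type.
The problem with a given number of vertices in $\RR^d$ was solved for $d+1$ vertices \cite{hadwiger}, for $d+2$ vertices \cite{bb}, and, with a computer, for six vertices in $\RR^3$ \cite{bk}; see also \cite{akiyama}.

We answer Steiner's question for the two exceptional regular polytopes in $\RR^4$ that are not simple.
For the first one, only the number of vertices has to be prescribed.

\begin{theorem}\label{thm:600}
If a convex polytope $P\subset\RR^4$ has at most $120$ vertices, then
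\[I(P)\ge 102400\,(\sqrt5-2)^3.\]
Equality holds if and only if $P$ is a regular $600$-cell.
\end{theorem}

\begin{theorem}\label{thm:24}
If a convex polytope $P\subset\RR^4$ has at most $24$ facets, each combinatorially equivalent to the octahedron, then $I(P)\ge 2048$.
Equality holds if and only if $P$ is a regular $24$-cell.
\end{theorem}

Matteo Novaga and Lark Song \cite{ns} recently proved that the regular 24-cell is optimal in a different class, that of parallelohedra.

Both proofs cut $P$ into convex slices, one for each facet, so that the volume of each slice is proportional to the area of its facet.
Once continued beyond $P$, the slices fill the space.
Hence their solid angles at infinity add up to the full angle, and so do their solid angles at each vertex.
Each theorem is then the sum of sharp inequalities for individual slices.
In \ref{thm:600} the number of facets may be as large as $7020$, so we need an inequality whose sum does not involve this number.
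Finding it is the main part of the work.

The idea of a balanced subdivision comes from Anton Petrunin's solution of Milnor's cartography problem \cite{petrunin}, which builds on Gary Lawlor's proof of the isoperimetric inequality \cite{lawlor}.
Our angle at infinity replaces the quantity $\pi-\operatorname{turn}K$ of \cite{petrunin}.
We cut along weighted bisectors, as Beniamin Bogosel, Dorin Bucur and Ilaria Fragal\`a \cite{bbf} did for polygons; they were inspired by the triangle coverings in \cite{sz}.
Counting vertices by the angles of simplices is familiar from the covering bound of Coxeter, Few and Rogers~\cite{cfr}.

\section{Balanced slices}

The \emph{solid angle} of a cone $T\subset\RR^4$ with apex at the origin is $\omega(T)=\area(T\cap\mathbb{S}^3)$; thus $\omega(\RR^4)=2\pi^2$.
If $T$ is spanned by a subset $Z$ of a hyperplane at distance $d>0$ from the origin, then
\begin{equation}\label{eq:angle}
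\omega(T)=d\int_Z|p|^{-4}\,dp.
\end{equation}

Write points of $\RR^4$ as $(y,t)\in\RR^3\times\RR$.
A closed convex set $K$ is called a \emph{slice} if the hyperplane $\{t=0\}$ meets its interior and the set $K^-=K\cap\{t\le0\}$ is bounded.
We call $K^-$ the \emph{land} and $F=K\cap\{t=0\}$ the \emph{coast} of $K$.
The slice is \emph{balanced} if
\[4\vol K^-=\area F.\]
For example, a cone over $F$ with apex at height $-1$ is balanced.

Let $T_xK$ be the tangent cone of $K$ at $x$, that is, the closed cone spanned by $K-x$.
Let $R=\{p: K+p\subset K\}$ be the recession cone; it lies in every $T_xK$.
The compact convex set $G=\{y:(y,1)\in R\}$ will be called the \emph{horizon} of $K$.
By \eqref{eq:angle},
\[\omega(R)=\int_G g,\qquad\text{where}\quad g(y)=(1+|y|^2)^{-2}.\]

\begin{lemma}\label{lem:cone}
Let $K$ be a balanced slice with $\omega(R)>0$.
Suppose that either
\begin{itemize}
\item $F$ is a tetrahedron, or
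\item $F$ is an octahedron with vertices on the coordinate axes, and $K$ is invariant under the three reflections $y_i\mapsto-y_i$.
\end{itemize}
Then $K$ lies in a cone $\hat K$ over $F$ with apex in $\{t<0\}$.
The horizon $\Delta$ of $\hat K$ contains $G$ and is a translate of $\kappa F$, where
\[\kappa=\vol K^-/\vol\hat K^-\le1.\]
In particular, $\omega(R)\le\kappa^3\area F$.
In the second case, we can take $\Delta=\kappa F$.
\end{lemma}

\begin{proof}
Translate $K$ horizontally, if necessary, so that
\[F=\{y:\langle u_j,y\rangle\le1\text{ for all }j\},\]
with one inequality for each face.
A supporting half-space of $K$ at an inner point of the $j$-th face has the form $\langle u_j,y\rangle\le1+q_jt$.

We can write $q_j=\kappa+\langle u_j,c\rangle$ for some $\kappa\in\RR$ and $c\in\RR^3$.
In the first case, this holds since the four points $u_j$ are affinely independent.
In the second, we choose the half-spaces symmetrically and take $c=0$.

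Let $\hat K$ be the intersection of these half-spaces.
Every $y\in G$ satisfies $\langle u_j,y-c\rangle\le\kappa$ for all $j$.
Since $\area G>0$, we get $\kappa>0$.
So $\hat K$ is a cone over $F$ with apex at height $-1/\kappa$ and horizon $c+\kappa F$.
Finally, $\kappa\vol\hat K^-=\tfrac14\area F=\vol K^-$.
\end{proof}

\section{Slicing}

Let $P$ be a normalized polytope with facets $F_1,\dots,F_f$.
Denote by $n_i$ the outer unit normal of $F_i$, and by $t_i$ the signed distance to its hyperplane, so that $t_i\le0$ on $P$.
Given positive weights $a_1,\dots,a_f$, set
\[K_i=\{x\in\RR^4: a_it_i(x)\ge a_jt_j(x)\text{ for all }j\}.\]
These sets are the domains of linearity of the convex function $\max_i a_it_i$, so they form a face-to-face subdivision of $\RR^4$.
With $t_i$ as the height, $K_i$ is a slice with coast $F_i$ and land $K_i\cap P$.

\begin{proposition}\label{prop:slicing}
The weights can be chosen so that all the slices $K_i$ are balanced.
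\end{proposition}

The following variational argument is standard; compare \cite{aha} and \cite[Section~3]{bbf}.

\begin{proof}
Put $a_i=\exp\lambda_i$ and consider the function
\[\Theta(\lambda)=\int_P\min_i\bigl(\lambda_i+\log|t_i|\bigr)-\tfrac14\sum_i\lambda_i\area F_i.\]
Almost everywhere, the minimum is attained by a single index.
Therefore $\Theta$ is continuous and
$\partial\Theta/\partial\lambda_i=\vol K_i^--\tfrac14\area F_i$.

Since $P$ is normalized, $\Theta$ does not change if one constant is added to all $\lambda_i$.
On the set $\{\min_i\lambda_i=0\}$, the integral is bounded above and the sum tends to infinity with $|\lambda|$.
So $\Theta$ has a maximum point, and it provides the weights.
\end{proof}

From now on, the weights are chosen in this way.
The recession cone $R_i$ of $K_i$ consists of the vectors $p$ for which $\langle a_jn_j,p\rangle$ is largest at $j=i$; so these cones cover $\RR^4$.
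The tangent cones of different slices at a common point have disjoint interiors.
This gives the following.

\begin{observation}\label{obs:count}
If $P$ has at most $v$ vertices, then
\[\sum_i\omega(R_i)\ge2\pi^2
\qquad\text{and}\qquad
\sum_i\sum_x\omega(T_xK_i)\le2\pi^2v,\]
where $x$ runs over the vertices of $F_i$.
\end{observation}

Let $Q$ be the normalized regular 600-cell or 24-cell.
The convex hull of a facet and the center of $Q$ will be called a \emph{pyramid of $Q$}.

\begin{lemma}\label{lem:rigid}
Suppose that every land $K_i^-$ is congruent to a pyramid of $Q$, with $F_i$ as the base.
Then $P$ is congruent to $Q$.
\end{lemma}

\begin{proof}
Suppose $F_i$ and $F_j$ share a triangle.
Near an inner point of this triangle, only the slices $K_i$ and $K_j$ are present.
So their lands meet in a three-dimensional face of both.
It is the convex hull of the triangle and either apex.
Hence the apexes coincide, and the two pyramids are mirror images in this face.
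Adjacent pyramids of $Q$ are related in the same way.
It remains to match one pyramid of $P$ with one of $Q$ and pass from neighbor to neighbor.
\end{proof}

\section{Octahedral coasts}

Let $\Omega(s)$ be the integral of $g$ over a regular octahedron of area $s$ centered at the origin.
The derivative $\Omega'(s)$ is the mean of $g$ over its boundary.
So $\Omega$ is strictly increasing and strictly concave, and $\Omega(0)=0$.

\begin{proposition}\label{prop:octa}
Let $K$ be a balanced slice whose coast $F$ is a combinatorial octahedron.
Then $\omega(R)\le\Omega(\area F)$.
In the case of equality, $F$ is regular and $K^-$ is the right pyramid of height $1$ over $F$.
\end{proposition}

Steiner symmetrized an octahedron along its three diagonals; we do this to the whole slice.
Recall that \emph{symmetrization} along a vector $d$ slides each chord parallel to $d$ until its midpoint lies in $d^\perp$.
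It preserves convexity and volume.
It strictly increases the integral of $g$ over a convex body in $\RR^3$, unless the body stays unchanged.

\begin{proof}
We can assume that $\omega(R)>0$.
Let $K'$, $F'$ and $G'$ be the symmetrals of $K$, $F$ and $G$ along a diagonal of $F$.
Then $K'$ is a balanced slice with coast $F'$.
The section of $K$ at height $t>0$ contains $y+tG$ for a fixed $y\in F$.
It follows that the horizon of $K'$ contains $G'$.

The octahedron $F$ consists of four tetrahedra around the chosen diagonal.
Over the projection of each of them, the chord length is an affine function that vanishes on the projection of the opposite edge.
So $F'$ is again an octahedron.
One of its diagonals is parallel to the chosen one; the other two are projections of the old diagonals to the mirror.

Repeat this step for the second diagonal and then for the third.
The three mirrors are mutually orthogonal, so the symmetries already obtained persist.
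We arrive at a slice as in the second case of \ref{lem:cone}.
Let $F^*$ be its coast, and let $G^*$ be the triple symmetral of $G$.
Then $G^*\subset F^*$, and
\[\omega(R)\le\int_{G^*}g\le\int_{F^*}g.\]

Now consider all octahedra of area equal to $\area F$ whose diagonals are orthogonal and have midpoints at the origin.
The integral of $g$ attains a maximum on this family.
Indeed, $g$ is integrable, and degenerating members lie in arbitrarily thin slabs.
Suppose two diagonals of a member have different lengths, so they span a rhombus that is not a square.
Symmetrize along a side of the rhombus, and then along a diagonal of the resulting rectangle.
We get a member with a larger integral.
So only regular octahedra are maximal, and the inequality follows.

In the case of equality, $G=G^*=F^*$ is a centered regular octahedron and $\area G=\area F$.
Let $F_t\subset\RR^3$ be the section of $K$ at height $-t<0$; then $F_t+tG\subset F$.
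By the Brunn--Minkowski inequality,
\[(\area F_t)^{1/3}\le(1-t)(\area F)^{1/3}\]
whenever $F_t\ne\varnothing$.
Since $K$ is balanced, $F_t\ne\varnothing$ for all $t<1$, and hence for $t=1$.
For $y\in F_1$ we get $F=y+G$.
The pyramid over $F$ with apex $(y,-1)$ lies in $K^-$ and has the same volume, so it equals $K^-$.
\end{proof}

\section{Tetrahedral coasts}

Let $\Lambda$ be the regular tetrahedron with vertices $e\in\{\pm1\}^3$ such that $e_1e_2e_3=1$; its area is $\tfrac83$.
The cone over $\sqrt u\,\Lambda\times\{1\}$ meets $\mathbb{S}^3$ in a regular tetrahedron.
Its edge length $\ell$ and dihedral angle $\theta$ satisfy
\[\cos\ell=\frac{1-u}{1+3u},\qquad\cos\theta=\frac{1-u}{3+u}.\]
Put
\[h=(\sqrt5-2)^2=0.055728\ldots\]
For $u=h$ we get $\ell=\tfrac\pi5$ and $\theta=\tfrac{2\pi}5$.
So the facets of the normalized regular 600-cell are congruent to $\sqrt h\,\Lambda$, and their total area is $S_0=1600\,h^{3/2}$.

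The tangent cones of our cone at the four vertices of $\sqrt u\,\Lambda\times\{1\}$ have total solid angle $2\pi(3\theta-\pi)$.
Let $\omega_u$ be the solid angle of the cone itself, and set
\[\phi(u)=\frac{\omega_u}{\frac83u^{3/2}},\qquad
\psi(u)=\frac{2\pi(3\theta-\pi)}{\frac83u^{3/2}}.\]
Note that $\phi(h)=2\pi^2/S_0$ and $\psi(h)=120\,\phi(h)$.
Define constants $\nu$ and $\mu$ by
\begin{equation}\label{eq:constants}
\phi'(h)=\nu\psi'(h),\qquad
\mu=\phi(h)-\nu\psi(h)=2\pi^2(1-120\nu)/S_0.
\end{equation}

Schl\"afli's formula says that the differential of the volume of a spherical tetrahedron is $\tfrac12\sum\ell_j\,d\theta_j$, the sum being taken over its edges.
Thus $d\omega_u=3\ell\,d\theta$, and the equation for $\nu$ becomes
\[\frac{1-120\nu}{1-10\nu}
=\frac{120\,h\,\theta'(h)}\pi
=\frac{120\sqrt2\,h}{\pi(3+h)\sqrt{1+h}}=0.95880\ldots\]
Hence
\[0.000373<\nu<0.000374\qquad\text{and}\qquad\mu>0.895.\]

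For a slice $K$ with tetrahedral coast $F$, put
\[\defect K=\mu-\frac{\omega(R)-\nu\sum_x\omega(T_xK)}{\area F},\]
where $x$ runs over the vertices of $F$.

\begin{proposition}\label{prop:tetra}
Every balanced slice with tetrahedral coast has nonnegative defect.

Suppose the defects of a sequence of such slices tend to zero.
Then, in the notation of \ref{lem:cone}, $\kappa\to1$ and, up to orthogonal transformations, $\Delta\to\sqrt h\,\Lambda$.
In particular, if $\defect K=0$, then $K^-$ is congruent to a pyramid of the $600$-cell, with $F$ as the base.
\end{proposition}

The difficulty is that replacing $K$ by $\hat K$ increases the angles at the vertices, and these angles enter with the unfavorable sign.
To control this, we need an inequality for cones in which the density of the angles is capped.

Consider a map $L(y)=(c+By,1)$ from $\RR^3$ to $\RR^4$, where $c\in\RR^3$ and $B$ is an invertible matrix.
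Choose uniformly at random a point $X\in\Lambda$, a vertex $e$ of $\Lambda$, and a point $\zeta$ in the face opposite to $e$.
Put $x=L(e)$ and $z=L(\zeta)$, and let $\rho$ be the distance from $z$ to the line $\RR x$.
Define
\begin{align*}
N&=\frac{3\pi}{2|x|\rho^3},&
M&=\min\bigl\{\tfrac14,\ \min_\Lambda|L|^{-4}\bigr\},\\
\Phi(L)&=\EE|L(X)|^{-4},&
\Psi(L)&=\EE\min\{4\nu N,M\}.
\end{align*}

\begin{lemma}\label{lem:main}
We have $\Phi(L)-\Psi(L)\le\mu$.
If $\Phi(L)-\Psi(L)\to\mu$ along a sequence, then $c\to0$ and $B^\top B\to h\,\mathrm{Id}$.
\end{lemma}

The lemma is proved in the next section.

\begin{proof}[Proof of \ref{prop:tetra}]
If $\omega(R)=0$, then $\defect K\ge\mu$.
Otherwise, apply \ref{lem:cone}.
Move the apex of $\hat K$ to the origin and rescale by $\kappa$; solid angles do not change.
We keep the names of the slices and of their lands.
The coast becomes $\Delta\times\{1\}$, which we write as $L(\Lambda)$.
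The defect of the original slice satisfies
\begin{equation}\label{eq:defect}
\kappa^{-3}\defect K=\mu\kappa^{-3}-\frac{\omega(R)-\nu\sum_x\omega(T_xK)}{\area\Delta}.
\end{equation}

Fix a vertex $x$.
The cone $T_x\hat K$ is swept out by the half-planes $\RR x+\RR_{\ge0}z$, where $z$ runs over the opposite triangle.
The inner rays of such a half-plane are spanned by the vector $z-x$ and the vectors
\[v_1(s)=x+s(z-x),\quad s>0,\qquad\qquad v_2(s)=sz-x,\quad0<s<1.\]
The cone $T_xK$ is convex and contains $z-x$.
So there are $s_1\in[0,\infty]$ and $s_2\in[0,1]$, depending on $x$ and $z$, such that $v_j(s)\in T_xK$ for $s>s_j$ and $v_j(s)\notin T_xK$ for $s<s_j$.

The points $v_1(s)$ lie in the hyperplane $\{t=1\}$.
The points $x+v_2(s)$ fill the facet of the simplex $\hat K^-$ opposite to $x$, and the area of this facet times its distance to $x$ is $\area\Delta$.
Therefore \eqref{eq:angle} gives
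\begin{equation}\label{eq:vertex}
\frac{\sum_x\omega(T_xK)}{\area\Delta}=4\,\EE N',
\quad\text{where}\quad
N'=\int_{s_1}^\infty\frac{3s^2\,ds}{|v_1(s)|^4}+\int_{s_2}^1\frac{3s^2\,ds}{|v_2(s)|^4}.
\end{equation}
In terms of the angle $\chi$ between $v_j(s)$ and $x$, both integrands equal $3\sin^2\chi\,|d\chi|/(|x|\rho^3)$.
Thus $N'=N$ if $s_1=s_2=0$.

The missing rays have a price.
First, $v_1(s)\notin R$ for $s<s_1$.
Hence
\[\frac{\omega(R)}{\area\Delta}\le\Phi(L)-\EE W,
\qquad\text{where}\quad
W=\int_0^{\min\{s_1,1\}}\frac{3s^2\,ds}{|v_1(s)|^4}.\]
Second, for $s<s_2$ the segment $[x,sz]$ meets $K$ only at $x$.
Comparing the volumes of the two lands, we get $1-\kappa\ge\EE s_2^3$.
Since $3\mu>\tfrac52$, it follows that
\[\mu\kappa^{-3}\ge\mu+3\mu(1-\kappa)\ge\mu+2\,\EE s_2^3+\tfrac12(1-\kappa).\]

We claim that
\[4\nu N'+W+2s_2^3\ge\min\{4\nu N,M\}.\]
If $s_1\ge1$, then $W\ge M$.
If $s_2\ge\tfrac12$, then $2s_2^3\ge M$.
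In the remaining case, the last coordinate of $v_2$ shows that $|v_2(s)|\ge\tfrac12$ for $s\le s_2$.
So $N-N'\le W+16s_2^3$, and the claim follows since $\nu<\tfrac1{32}$.

Substituting these estimates into \eqref{eq:defect}, we get
\[\kappa^{-3}\defect K\ge\bigl[\mu-\Phi(L)+\Psi(L)\bigr]+\tfrac12(1-\kappa).\]
By \ref{lem:main}, both terms on the right are nonnegative.
By \ref{lem:cone}, $\defect K\ge\mu-\kappa^3$.
So if the defect tends to zero, then $\kappa$ stays away from zero and both terms tend to zero.
It remains to apply the second part of \ref{lem:main}.
\end{proof}

\section{Computations}

\begin{proof}[Proof of \ref{lem:main}]
We expand $\Phi$ and $\Psi$ at the \emph{model} $c=0$, $B=\sqrt h\,\mathrm{Id}$; the subscript $0$ marks values at the model.
The constant $\nu$ is chosen so that the terms linear in $B^\top B$ cancel, and we have to compare the remainders.

Put $\tau=|c|^2$, $b=B^\top c$ and $D=B^\top B-h\,\mathrm{Id}$.
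Write the diagonal part of $D$ as $\sigma\,\mathrm{Id}+A$ with $\tr A=0$.
Set $o=(D_{23},D_{13},D_{12})$ and $|A|^2=\tr A^2$.

The tetrahedron $\Lambda$ is invariant under permutations of coordinates and under changes of two signs.
Averaging over this group kills every expression that is linear in $A$, $o$ or $b$.
The section of $\Lambda$ at a given $X_3$ is the rectangle $|X_1\pm X_2|\le1\pm X_3$, and integration gives
\[\EE X_i^2=\tfrac15,\quad
\EE X_1X_2X_3=\tfrac1{15},\quad
\EE X_i^4=\tfrac3{35},\quad
\EE X_i^2X_j^2=\tfrac1{21}\quad(i\ne j).\]
All other monomials of degree $1$ to $4$ have zero mean.
Let
\[U=|c+BX|^2,\qquad m=\EE U=\tau+\tfrac15\tr B^\top B=\tau+\tfrac35(h+\sigma).\]

In the first four steps we assume that $m\le\tfrac1{18}$.
Then
\begin{equation}\label{eq:small}
m<h,\qquad\tau+\tfrac35\sigma<0.023,\qquad|\sigma|\le h,\qquad|b|^2\le\tfrac5{18}\tau.
\end{equation}

\parit{Step 1: an upper bound for $\Phi$.}
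We have $\Phi=\EE(1+U)^{-2}$, $U_0=h|X|^2$, and
\[U-U_0=\langle DX,X\rangle+2\langle b,X\rangle+\tau.\]
By Taylor's formula,
\[(1+U)^{-2}\le(1+U_0)^{-2}-2(1+U_0)^{-3}(U-U_0)+3(U-U_0)^2.\]
By symmetry, the first two terms have mean
\[\phi(h)+\phi'(h)\sigma-2\tau\,\EE(1+U_0)^{-3}.\]
By Jensen's inequality, $\EE(1+U_0)^{-3}\ge(1+\tfrac35h)^{-3}>0.905$.
The moments above give
\[\EE(U-U_0)^2=\tfrac{19}{35}\sigma^2+\tau(\tau+\tfrac65\sigma)+\tfrac4{105}|A|^2+\tfrac4{21}|o|^2+\tfrac8{15}\langle o,b\rangle+\tfrac45|b|^2.\]
By \eqref{eq:small}, $\tau+\tfrac65\sigma<0.046$.
Therefore
\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi\le{}&\phi(h)+\phi'(h)\sigma-1.67\,\tau+1.63\,\sigma^2\\
&+0.115\,|A|^2+0.58\,|o|^2+1.6\,|o||b|+2.4\,|b|^2.
\end{aligned}
\end{equation}

\parit{Step 2: a quadratic minorant for $\Psi$.}
Set
\[\alpha=\cos\tfrac\pi5,\quad\beta=\alpha+\tfrac13,\quad\gamma=1-\alpha,\quad
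\eta=\zeta+\tfrac13e,\quad w=\zeta-\alpha e=\eta-\beta e.\]
Given $e$, the point $\eta$ is uniform in a centered regular triangle in $e^\perp$, and
\[|\eta|^2\le\tfrac83,\qquad\EE|\eta|^2=\tfrac23,\qquad\EE|\eta|^4=\tfrac{32}{45}.\]
Consider the quantities
\[p=|x|^2=1+|c+Be|^2,\qquad q=|z-\alpha x|^2=\gamma^2+|\gamma c+Bw|^2.\]
Note that $\rho^2\le q$, with equality at the model.
Further, $p_0=1+3h$ and $q_0=\gamma^2+3h\beta^2+h|\eta|^2$, so
\[0.2546<q_0<0.4033.\]
Since $\EE|z_0|^2=1+h=\tfrac12(1+\alpha)p_0$ and $4\alpha^2=2\alpha+1$, we also have
\[\EE q_0=\EE|z_0|^2-\alpha^2p_0=\tfrac14p_0<0.2918.\]

Define $\delta$ and $J$ by
\[1+\delta=\frac p{4p_0}+\frac{3q}{4q_0},\qquad
J=4\nu N_0=Cq_0^{-3/2},\quad\text{where}\quad C=\frac{6\pi\nu}{\sqrt{p_0}}.\]
Then $0.0065<C<0.0066$ and $J<\tfrac1{16}$.
By the AM--GM inequality,
\begin{equation}\label{eq:amgm}
4\nu N\ge J\,(p/p_0)^{-1/2}(q/q_0)^{-3/2}\ge J(1+\delta)^{-2}.
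\end{equation}

By the Cauchy--Schwarz inequality, $|kc+By|^2\le(k^2+5|y|^2)m$ for any $k\in\RR$ and $y\in\RR^3$.
So $p\le1+16m<2$, which implies $M=\tfrac14$.
Likewise, since $m<h$,
\[q\le5q_0-(4-h)\gamma^2<4.65\,q_0.\]
It follows that $-1<\delta<3$.
On this interval,
\[(1+\delta)^{-2}=1-2\delta+\frac{3+2\delta}{(1+\delta)^2}\,\delta^2\ge1-2\delta+\tfrac9{16}\delta^2.\]
The right-hand side is less than $4$, so its product with $J$ is less than $M$.
Hence
\[\Psi\ge\EE[J(1-2\delta)]+\tfrac9{16}\EE[J\delta^2].\]

Note that
\begin{align*}
p-p_0&=\langle De,e\rangle+2\langle b,e\rangle+\tau,\\
q-q_0&=\langle Dw,w\rangle+2\gamma\langle b,w\rangle+\gamma^2\tau.
\end{align*}
By symmetry, $\EE[J(1-2\delta)]$ is an affine function of $\sigma$ and $\tau$ alone.
For $c=0$ and $B=\sqrt{h+\sigma}\,\mathrm{Id}$, formula \eqref{eq:vertex} applied to the cone gives $4\,\EE N=\psi(h+\sigma)$.
So by \eqref{eq:amgm}, for $\tau=0$ our affine function lies below $\nu\psi(h+\sigma)$ and touches it at $\sigma=0$.
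This determines the coefficient of $\sigma$.
The coefficient of $\tau$ in $\delta$ is $1/(4p_0)+3\gamma^2/(4q_0)<0.4$.
Thus
\begin{equation}\label{eq:linear}
\EE[J(1-2\delta)]\ge\nu\psi(h)+\nu\psi'(h)\sigma-0.05\,\tau.
\end{equation}

\parit{Step 3: the quadratic term.}
Given $e$, the vector $\eta$ has zero mean, and its covariance is $\tfrac13$ of the projection to $e^\perp$.
Also, $\langle De,e\rangle=3\sigma+2\langle o,e\rangle$.
Using $\EE q_0=\tfrac14p_0$, we get
\[\EE[\,q_0\delta\mid e\,]=k_1\sigma+k_2\tau+\langle k_3o-k_4b,\,e\rangle,\]
where
\begin{align*}
k_1&=\tfrac94\beta^2+\tfrac{11}{16}=3.623\ldots,&
k_2&=\tfrac34\gamma^2+\tfrac1{16}=0.089\ldots,\\
k_3&=\tfrac32\beta^2-\tfrac1{24}=1.915\ldots,&
k_4&=\tfrac32\beta\gamma-\tfrac18=0.202\ldots
\end{align*}

To detect $A$, we use the function $\xi=\langle Ae,\eta\rangle$.
Since $Ae\perp e$ and $|Ae|=|A|$, we have $\EE\xi^2=\tfrac13|A|^2$.
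The mean of a cubic form over a centered triangle is $\tfrac1{30}$ of the sum of its values at the vertices.
For $e=(1,1,1)$, these vertices are the permutations of $(\tfrac43,-\tfrac23,-\tfrac23)$.
Hence $\EE[\langle A\eta,\eta\rangle\xi]=\tfrac4{45}|A|^2$.

In $\EE[q_0\delta\xi]$, the terms with $o$ and $b$ cancel under the sign changes.
The terms with $\sigma$ and $\tau$ cancel under the threefold rotation about $e$.
Since $\langle Aw,w\rangle=\langle A\eta,\eta\rangle-2\beta\xi$, we obtain
\[\EE[q_0\delta\xi]=-k_5|A|^2,\qquad k_5=\tfrac12\beta-\tfrac1{15}>\tfrac12.\]

The five functions $1,e_1,e_2,e_3,\xi$ are orthogonal with respect to any weight that depends only on $|\eta|$.
Multiply them by $q_0/J$ and apply Bessel's inequality to $\delta$, with weight $J$.
By the threefold symmetry, $\EE[q_0^{7/2}\xi^2]=\tfrac12|A|^2\,\EE[q_0^{7/2}|\eta|^2]$, so we get
\[\EE[J\delta^2]\ge
C\,\frac{(k_1\sigma+k_2\tau)^2+|k_3o-k_4b|^2}{\EE q_0^{7/2}}
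+C\,\frac{2k_5^2|A|^2}{\EE[q_0^{7/2}|\eta|^2]}.\]

The variance of $q_0$ is $\tfrac4{15}h^2$, so Taylor's formula gives
\[\EE q_0^{7/2}\le0.2918^{7/2}+\tfrac{35}8\cdot0.4033^{3/2}\cdot\tfrac4{15}h^2<0.0145.\]
Further, $q_0^{7/2}$ is a convex function of $|\eta|^2\in[0,\tfrac83]$.
Bounding it by the chord, we get
\[\EE[q_0^{7/2}|\eta|^2]\le\tfrac25\cdot0.2547^{7/2}+\tfrac4{15}\cdot0.4033^{7/2}<0.0145.\]
Since $\tfrac9{16}\cdot\tfrac{0.0065}{0.0145}>\tfrac14$ and $|\sigma|\le h$, it follows that
\begin{equation}\label{eq:quadratic}
\tfrac9{16}\EE[J\delta^2]\ge3\sigma^2-0.01\,\tau+0.91\,|o|^2-0.2\,|o||b|+0.125\,|A|^2.
\end{equation}

\parit{Step 4: comparison.}
By \eqref{eq:constants}, \eqref{eq:Phi}, \eqref{eq:linear} and \eqref{eq:quadratic},
\[\mu-\Phi+\Psi\ge1.61\,\tau+\sigma^2+0.01\,|A|^2+0.33\,|o|^2-1.8\,|o||b|-2.4\,|b|^2.\]
We have $1.8\,|o||b|\le0.3\,|o|^2+2.7\,|b|^2$, and $5.1\,|b|^2\le1.42\,\tau$ by \eqref{eq:small}.
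Therefore
\begin{equation}\label{eq:final}
\mu-\Phi+\Psi\ge0.01\,(\tau+\sigma^2+|A|^2+|o|^2).
\end{equation}
This proves both statements of the lemma in the range $m\le\tfrac1{18}$.

\parit{Step 5: large tetrahedra.}
First let us show that, for any $L$,
\begin{equation}\label{eq:moments}
\EE U^2\le\tfrac92m^2.
\end{equation}
By Minkowski's inequality, it suffices to check that $\EE Y^4\le\tfrac92(\EE Y^2)^2$ for each coordinate $Y$ of $c+BX$.
After scaling, $Y=k+\langle a,X\rangle$ with $|a|^2=5$, so $\EE Y^2=1+k^2$.
The third moment of $\langle a,X\rangle$ is $\tfrac25a_1a_2a_3\in[-1,1]$.
Its fourth moment is $\tfrac{15}7+\tfrac4{35}\sum_{i<j}a_i^2a_j^2\le\tfrac{65}{21}$.
Hence
\[\EE Y^4\le k^4+6k^2+4|k|+3.1\le\tfrac92(1+k^2)^2,\]
where we used $4|k|\le1.4+3k^2$.

Now suppose that $L$ has $m=\tfrac1{18}$.
For $r\ge1$, let $L_r$ be obtained by multiplying $c$ and $B$ by $\sqrt r$.
Every map not yet considered has this form.

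Write $1-(1+U)^{-3}=U\,H(U)$, where the function $H(U)=\sum_{j=1}^3(1+U)^{-j}$ is convex and decreasing.
By Jensen's inequality with weight $U/m$ and by \eqref{eq:moments},
\[\EE(1+U)^{-3}\le1-\tfrac1{18}H(\tfrac14)<0.892<\mu-0.003.\]
Consequently, for $r\ge1$,
\[\frac d{dr}\Bigl[r^2\bigl(\mu-\Phi(L_r)\bigr)\Bigr]=2r\bigl(\mu-\EE(1+rU)^{-3}\bigr)\ge0.006\,r.\]
On the other hand, $L_r$ is the composition of $L$ with a linear map of norm $\sqrt r$.
So $|x|$, $\rho$ and $|L|$ grow at most by this factor, and $r^2\Psi(L_r)\ge\Psi(L)$.
Altogether,
\[\mu-\Phi(L_r)+\Psi(L_r)\ge r^{-2}\bigl[\mu-\Phi(L)+\Psi(L)\bigr]+0.003\,(1-r^{-2}).\]
For $L$ we have $\tau+\tfrac35\sigma>0.022$.
By \eqref{eq:final}, the right-hand side is bounded below by a positive absolute constant.
\end{proof}

\section{Assembling the proofs}

\begin{proof}[Proof of \ref{thm:600}]
Assume that $P$ is normalized.
We need to show that $\area\partial P\ge S_0$.

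Suppose first that $P$ is simplicial, and let $K_i$ be the slices provided by \ref{prop:slicing}.
By \ref{prop:tetra}, \ref{obs:count} and \eqref{eq:constants},
\begin{equation}\label{eq:sum}
\begin{aligned}
0\le\sum_i\area F_i\cdot\defect K_i&\le\mu\area\partial P-2\pi^2(1-120\nu)\\
&=\mu\,(\area\partial P-S_0).
\end{aligned}
\end{equation}
If $\area\partial P=S_0$, then all the defects vanish, and $P$ is a regular 600-cell by \ref{prop:tetra} and \ref{lem:rigid}.

In general, perturb the vertices of $P$ and rescale.
This gives a sequence of normalized simplicial polytopes with at most 120 vertices that converges to $P$.
The inequality passes to the limit.
It remains to show that $P$ is simplicial if $\area\partial P=S_0$.

Passing to a subsequence, we can assume that the approximating polytopes have the same number of facets, and that their facets and outer normals converge.
The limit tetrahedra cover $\partial P$, and their total area is $S_0$; some of them may be degenerate.
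By \eqref{eq:sum}, the defects that correspond to nondegenerate tetrahedra tend to zero.
By \ref{prop:tetra}, each of these tetrahedra is congruent to $\sqrt h\,\Lambda$, so there are exactly 600 of them.

Moreover, for each of them, the recession cones of $\hat K_i$ converge to a regular cone of solid angle $2\pi^2/600$, whose axis is the limit normal.
For the degenerate tetrahedra, $\omega(R_i)\le\area F_i\to0$ by \ref{lem:cone}.
Since the cones $R_i$ cover the space, so do the 600 limit cones.
Their solid angles add up to $2\pi^2$; hence their interiors are disjoint and their axes are distinct.
Thus the 600 tetrahedra lie in different facets of $P$.
Since they cover $\partial P$, they are the facets of $P$.
\end{proof}

\begin{proof}[Proof of \ref{thm:24}]
The facets of the normalized regular 24-cell have area $\tfrac43$, so $24\,\Omega(\tfrac43)=2\pi^2$.
Normalize $P$ and apply \ref{prop:slicing}.
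By \ref{obs:count}, \ref{prop:octa} and concavity,
\[24\,\Omega(\tfrac43)\le\sum_i\omega(R_i)\le\sum_i\Omega(\area F_i)\le24\,\Omega\bigl(\tfrac1{24}\area\partial P\bigr).\]
Therefore $\area\partial P\ge32$.

In the case of equality, strict concavity implies that there are 24 facets, each of area $\tfrac43$.
By \ref{prop:octa}, every land is congruent to a pyramid of the 24-cell, and \ref{lem:rigid} applies.
\end{proof}

\section{Remarks}

Balancing is what replaces Lindel\"of's theorem.
If $P$ is cut into pyramids with a common apex, then their heights may differ, and an individual pyramid can violate the required inequality.
The balanced slices need not have a common point, but the solid angles still add up correctly.

The following question is not settled here.

\medskip
\noindent\textbf{Question.}
\textit{Does the regular cross-polytope have the least surface area among convex polytopes in $\RR^d$, $d\ge4$, of a given volume with at most $2d$ vertices?}
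\medskip

The slicing and the counting of angles work in every dimension.
What is missing is an analog of \ref{prop:tetra}.
The estimates in Section~6 use that the facets of the 600-cell are small compared with its inradius, and they do not cover even the case $d=4$.

\end{document}
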